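\documentclass[11pt,twoside]{amsart}
\usepackage{amssymb,amsmath,amsthm,mathtools}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}
\newcommand{\Db}{{\rm D}^{\rm b}}
\newcommand{\Aut}{{\rm Aut}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\End}{{\rm End}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\Stab}{{\rm Stab}}
\newcommand{\gr}{{\rm gr}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\OO}{{\rm O}}
\newcommand{\ka}{{\mathcal A}}
\newcommand{\kc}{{\mathcal C}}
\newcommand{\kd}{{\mathcal D}}
\newcommand{\kf}{{\mathcal F}}
\newcommand{\kh}{{\mathcal H}}
\newcommand{\km}{{\mathcal M}}
\newcommand{\kn}{{\mathcal N}}
\newcommand{\ko}{{\mathcal O}}
\newcommand{\kp}{{\mathcal P}}
\newcommand{\ks}{{\mathcal S}}
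\newcommand{\kv}{{\mathcal V}}
\newcommand{\ky}{{\mathcal Y}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\renewcommand{\cong}{\simeq}

\begin{document}

\title{Autoequivalences of the K3 category of a cubic fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}\noindent
The group of autoequivalences of the K3 category $\ka_X$ of a very general cubic fourfold $X$ was computed by Huybrechts, who conjectured that for any smooth cubic it is described by the fundamental group of a period stack.

We prove this conjecture for all smooth cubic fourfolds. The main step is to show that the distinguished component of the space of stability conditions on $\ka_X$ is preserved by all autoequivalences and is simply connected. Both facts follow from a study of the mass near points where spherical objects become massless.
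\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}

Let $X\subset\PP^5$ be a smooth complex cubic and let
$$\ka_X\coloneqq\langle\ko,\ko(1),\ko(2)\rangle^\perp\subset\Db(X)$$
be Kuznetsov's K3 category. Its autoequivalences, which are all of Fourier--Mukai type \cite{LPZ}, act by Hodge isometries on the Mukai lattice of Addington and Thomas \cite{AT}:
$$\rho\colon\Aut(\ka_X)\to\Aut(\widetilde H(\ka_X,\ZZ)).$$
Write $\Aut_s(\ka_X)$ for the subgroup acting trivially on the transcendental lattice, and $\Aut^+$ for the group of Hodge isometries that preserve the orientation of the four positive directions. Huybrechts \cite[Thm.\ 1.2]{Huy} proved that for very general $X$ the group $\Aut_s(\ka_X)$ is infinite cyclic and contains $\ZZ\cdot[2]$ with index three, and that ${\rm Im}(\rho)\subset\Aut^+$ for non-special $X$. For arbitrary $X$ he proposed a description \cite[Conj.\ 3.15]{Huy} modelled on Bridgeland's conjecture for K3 surfaces \cite{BrK3}. The purpose of this paper is to prove it.

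\subsection{} Let $N\coloneqq\widetilde H^{1,1}(\ka_X,\ZZ)$. This even lattice has two positive directions and contains $A_2=\langle\lambda_1,\lambda_2\rangle$. Its $(-2)$-classes will be called roots. Denote by $\kp\subset N\otimes\CC\cong\Hom(N,\CC)$ the set of vectors whose real and imaginary parts span a positive plane, and by $P$ the period domain of oriented positive planes in $N\otimes\RR$. Removing $\delta^\perp$ for all roots $\delta$ gives $\kp_0\subset\kp$ and $P_0\subset P$. Each of these spaces has two components. By \cite{BLMS,BLM}, the space of stability conditions on $\ka_X$ has a distinguished connected component for which the central charge is a covering
$$\Stab^\dagger(\ka_X)\to\kp_0^+$$
of one component of $\kp_0$. Finally, let $\OO\subset\OO(N)$ be the subgroup acting trivially on the discriminant group.

\begin{thm}\label{thm:Aut}
Let $X\subset\PP^5$ be any smooth cubic.

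{\rm i)} There is an isomorphism $\Aut(\ka_X)\cong\pi_1^{\rm st}[\kp_0^+/\Aut^+]$ and hence an exact sequence
$$1\to\pi_1(\kp_0^+)\to\Aut(\ka_X)\xrightarrow{\ \rho\ }\Aut^+\to1.$$
The kernel of $\rho$ is generated by $[2]$ and by squares of spherical twists.

{\rm ii)} There is an isomorphism $\Aut_s(\ka_X)/\ZZ\cdot[2]\cong\pi_1^{\rm st}[P_0/\OO]$.
\end{thm}

Part ii) is \cite[Conj.\ 3.15]{Huy}. The quotient by $\ZZ\cdot[2]$ is not displayed there, but it is needed: for non-special $X$ the right hand side is $\ZZ/3\ZZ$. The theorem is deduced from the following one.

\begin{thm}\label{thm:Stab}
For every smooth cubic $X$, the component $\Stab^\dagger(\ka_X)$ is preserved by all autoequivalences of $\ka_X$ and is contractible.
\end{thm}

\begin{cor}\label{cor:intro}
{\rm i)} The group $\Aut(\ka_X)$ is finitely presented.

{\rm ii)} If $N$ contains no roots, then ${\rm Ker}(\rho)=\ZZ\cdot[2]$. In particular, $\Aut_s(\ka_X)$ is infinite cyclic for every non-special cubic.

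{\rm iii)} If $\ka_X\cong\Db(S,\alpha)$ for a twisted K3 surface, then the whole space of numerical stability conditions on $\ka_X$ with the support property is contractible.
\end{cor}

We do not decide whether, for the remaining cubics, that space has further components.

\subsection{} The mass $m_G(\sigma)$ of an object $G$ is the sum of the numbers $|Z_\sigma(A)|$ over its Harder--Narasimhan factors $A$. Call $\sigma$ \emph{normalized} if $\re Z_\sigma$ and $\im Z_\sigma$ are orthonormal. The normalized stability conditions in $\Stab^\dagger(\ka_X)$, taken up to rotation, form a covering of $P_0^+$. So $m_G$ defines a function on the universal cover $\ky$ of $P_0^+$. Let $\overline\ky$ be the completion of $\ky$ for the invariant metric of $P^+$, and extend $m_G$ to $\overline\ky$ by taking lower limits.

\begin{thm}\label{thm:mass}
Let $G\in\ka_X$ be any object.

{\rm i)} One has $\inf_\ky m_G^2\leq2\dim\Ext^*(G,G)$.

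{\rm ii)} The function $m_G$ is convex along every geodesic of $\overline\ky$.
\end{thm}

The first assertion leads to the invariance of $\Stab^\dagger(\ka_X)$, the second to its simple connectedness. In both, the difficulty lies at the points of $\overline\ky\setminus\ky$, where an arbitrary ADE configuration of spherical objects can be massless. Our main tool, Proposition \ref{prop:straight}, reduces inequalities at such a point to a few standard objects.

\subsection{} Two parts of Theorem \ref{thm:Aut} were known and will be used. Guo and Zhang \cite{GZ} proved that $\Aut^+\subset{\rm Im}(\rho)$. Ouchi \cite[Thm.\ 6.1]{Ou1} proved that $\rho$ is injective on the stabilizer of the stability condition constructed in \cite{BLMS}. For K3 surfaces of Picard rank one, the analogues of Theorems \ref{thm:Aut} and \ref{thm:Stab} are due to Bayer and Bridgeland \cite{BB}.

The closest earlier work is that of Fan, Lee, and Li \cite{FLL}, from which we take the idea of studying the mass on $\overline\ky$. Building on Allcock \cite{All}, they show that $\Stab^\dagger$ is contractible \emph{if} Theorem \ref{thm:mass}, ii) holds for spherical objects. They also announce this convexity, with the proof deferred to a sequel, on which we do not rely. The invariance of $\Stab^\dagger$ is not part of their announcement. For twisted K3 surfaces, Ouchi \cite{Ou2} shows that the autoequivalences act transitively on the set of components; he also reports proposed proofs, not yet written up, of contractibility and invariance for K3 surfaces.

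Lemma \ref{lem:match} is a weighted form of Mukai's lemma, cf.\ \cite[Sec.\ 2]{HMS}. Massless subcategories are studied in general in \cite{BPPW}. Framings, and the projection of classes away from a finite root system, are also central to the work \cite{OAI} on Artin groups.

\subsection{} Section \ref{sec:Filt} collects what we need on filtrations and ADE configurations. Section \ref{sec:Framed} introduces framed objects and proves the reduction just mentioned. In Section \ref{sec:Boundary} it is applied to the mass near the boundary. Section \ref{sec:Lines} contains the input from the geometry of the cubic. The theorems are proved in Section \ref{sec:Proofs}.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Filtrations and ADE configurations}\label{sec:Filt}

All categories are $\CC$-linear and dg enhanced. Cones, fibres, and fibre products are understood in the homotopical sense. For a complex $C$ we put $h(C)\coloneqq\dim H^*(C)$. Throughout, $\kd$ is a proper category with Serre functor $[2]$. For $G,G'\in\kd$ we write $(v(G).v(G'))=-\chi(G,G')$ and $h(G)\coloneqq\dim\Ext^*(G,G)$.

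\subsection{} A \emph{filtration} of an object $G$ is a finite descending filtration $G_{>\theta}$ indexed by $\theta\in\RR$. We write $G_{\leq\theta}$ for the cone of $G_{>\theta}\to G$ and $G_\phi$ for the graded pieces. The $\phi$ with $G_\phi\ne0$ are the \emph{labels}. For filtered objects $G,G'$ the complex $\Hom^\bullet(G,G')$ is filtered, with
$$\gr^p=\bigoplus_{\phi'-\phi=p}\Hom^\bullet(G_\phi,G'_{\phi'}).$$
For a filtered complex $C$, a class in $H^k(\gr^pC)$ is said to have \emph{level} $k+p$. Up to filtered quasi-isomorphism, $C$ is a direct sum of complexes with one generator and of acyclic complexes with two generators, whose levels differ by more than one. In this form, the generators of level $>s$ span a subcomplex. Every filtered morphism from a complex with levels $>s$ to one with levels $\leq s$ is zero.

A filtration of $G$ is \emph{ordered} if all levels of $\Hom^\bullet(G,G)$ are non-negative. Harder--Narasimhan filtrations are ordered. For an ordered filtration in $\kd$, Serre duality shows that all levels lie in $[0,2]$.

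For $0<s<1$ put $e_s(p)\coloneqq(-1)^{\lfloor s-p\rfloor}$ and $d\mu\coloneqq\frac\pi2\sin(\pi s)\,ds$. Then
\begin{equation}\label{eqn:cos}
\int_0^1e_s(p)\,d\mu=\cos(\pi p).
\end{equation}

\begin{lem}\label{lem:match}
If $\gr\, C$ has finite-dimensional cohomology and all levels lie in $[0,2]$, then
$$h(C)+\sum_pe_s(p)\chi(\gr^pC)\geq0.$$
\end{lem}

\begin{proof}
A generator contributes $-1$ to the sum if its level lies in $(s,s+1]$, and $+1$ otherwise. At most one generator of an acyclic summand has its level in $(s,s+1]$, and every other generator contributes $1$ to $h(C)$.
\end{proof}

\subsection{}\label{sec:ADE} An \emph{ADE subcategory} $\kn\subset\kd$ is a thick subcategory generated by spherical objects $S_1,\ldots,S_r$ such that $\Ext^*(S_i,S_j)$, $i\ne j$, sits in degree one and has the dimension prescribed by a simply laced Dynkin diagram, possibly disconnected or empty. The Euler form makes $K\coloneqq K(\kn)\otimes\RR$ a Euclidean space.

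Let $\kv\supset\kn$ be the category of dg modules over $\kn$ with finite-dimensional total cohomology on each object, and put $\kc\coloneqq\kv/\kn$. An object $V\in\kv$ has a class $[V]\in K$, defined by $\chi(Y,[V])=\chi(Y,V)$ for $Y\in\kn$. It is called \emph{minimal} for a heart $\kh\subset\kn$ if $\Ext^k(\kh,V)=0$ for $k\ne1$. The minimal objects for $\langle S_1,\ldots,S_r\rangle$ are the direct sums of the simple modules $V_1,\ldots,V_r$, where $\dim\Ext^1(S_j,V_i)=\delta_{ij}$.

The algebra $\bigoplus\Ext^*(S_i,S_j)$ is intrinsically formal, see \cite{LW}. So Koszul duality identifies $\kv$ with the perfect derived category of the derived preprojective algebra of the diagram, $\kn$ with its finite-dimensional derived category, and the $V_i$ with shifts of the indecomposable projectives. We use the following known facts.

\smallskip
a) The categories $\kv$ and $\kc$ are Hom-finite and Krull--Schmidt, and $\Hom^\bullet(Y,V)^*\cong\Hom^\bullet(V,Y[2])$ functorially in $Y\in\kn$ and $V\in\kv$. The images of $V_1,\ldots,V_r$ are the distinct indecomposable objects of $\kc$. See \cite{Kel} and \cite[Sec.\ 5]{IY}.

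b) The space $\Stab(\kn)$ is contractible. It is the universal cover of the complement of the root hyperplanes in $\Hom(K,\CC)$. Every bounded heart of $\kn$ is the image of $\langle S_1,\ldots,S_r\rangle$ under a product of spherical twists. See \cite{BrKl} and \cite[Sec.\ 8]{AMY}.

c) If $V\in\kv$ satisfies $\Ext^{>0}(V,V)=0$, then $V$ is minimal for some heart. Indeed, $\kv$ is silting-discrete \cite[Sec.\ 8]{AMY}, so $V$ is a summand of a silting object \cite[Thm.\ 2.15]{AM}.
\smallskip

Spherical twists act on $\kv$, by reflections on $K$, and trivially on $\kc$.

For $V,V'\in\kv$ put $T(V,V')\coloneqq\Hom^\bullet_\kc(V,V')$. There is an exact triangle
\begin{equation}\label{eqn:triangle}
\Gamma(V,V')\to\Hom^\bullet_\kv(V,V')\to T(V,V'),\qquad\Gamma(V,V')\coloneqq\mathop{\rm colim}_{Y\to V',\,Y\in\kn}\Hom^\bullet(V,Y).
\end{equation}
The next lemma is a form of Amiot's duality \cite{Ami}.

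\begin{lem}\label{lem:dual}
The dual of {\rm(\ref{eqn:triangle})} is functorially isomorphic to
$$T(V',V)[1]\to\Gamma(V',V)[2]\to\Hom_\kv^\bullet(V',V)[2].$$
\end{lem}

\begin{proof}
As a module, $V'$ is the colimit of the $Y\to V'$. So a) gives
$$\Gamma(V,V')^*\cong\lim\Hom^\bullet(Y,V[2])\cong\Hom^\bullet(V',V[2]).$$
Thus $\Gamma\to\Hom^\bullet$ and its transpose are natural transformations between the same bifunctors. Both are invertible if the second argument is in $\kn$. Since $\Gamma(V,-)$ is the left Kan extension of its restriction to $\kn$, they differ by an automorphism of $\Gamma$.
\end{proof}

Restricting $\Hom^\bullet(-,G)$ to $\kn$ defines a functor $\kd\to\kv$, which we suppress in the notation. The class $[G]$ is the orthogonal projection of $v(G)$ to $K$. The functor preserves morphisms from objects of $\kn$ and, by Serre duality, morphisms to them. Hence it preserves $\Gamma$, and
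\begin{equation}\label{eqn:square}
\Hom^\bullet_\kd(G,G')\cong\Hom^\bullet_\kv(G,G')\times_{T(G,G')}\Hom^\bullet_{\kd/\kn}(G,G').
\end{equation}

\subsection{} Let $\sigma\in\Stab(\kn)$ have slicing $\ks$. For objects $A,B$ of $\kd$ or $\kv$ we have
\begin{equation}\label{eqn:van}
\Hom(A,\ks({\leq}\theta))=0=\Hom(\ks({>}\theta),B)\quad\Longrightarrow\quad H^{\leq0}\Gamma(A,B)=0,
\end{equation}
because every $Y\to B$ factors through $Y_{\leq\theta}$. Furthermore, every object $E$ has a \emph{universal morphism} to an object of $\ks({\leq}\theta)$, i.e.\ one whose fibre is left orthogonal to $\ks({\leq}\theta)$. To see this, truncate $E$ for the standard t-structure of the preprojective algebra attached by b) to $\ks(\theta,\theta+1]$. Dually, $E$ receives a universal morphism from an object of $\ks({>}\theta)$.

\begin{lem}\label{lem:adapted}
Let $G$ be an object of $\kd$ or $\kv$. A filtration of $G$ modulo $\kn$ lifts uniquely to a filtration of $G$ such that
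$$\Hom(\ks({>}\phi),G_\phi)=0=\Hom(G_\phi,\ks({<}\phi))\quad\text{for all }\phi.$$
\end{lem}

We call this lift \emph{adapted} to $\sigma$. It may have additional labels, with graded pieces in $\kn$.

\begin{proof}
Lift the step at $\theta$ to some $A\to G$. Replace $A$ by the fibre of its universal morphism to $\ks({\leq}\theta)$, and then enlarge it by the universal morphism from $\ks({>}\theta)$ to $G/A$. The result $G_{>\theta}$ and its cone $G_{\leq\theta}$ satisfy the hypothesis of (\ref{eqn:van}). For $\theta\geq\theta'$ we get $H^{\leq0}\Gamma(G_{>\theta},G_{\leq\theta'})=0$. So the given morphism $G_{>\theta}\to G_{>\theta'}$ modulo $\kn$ lifts uniquely to a morphism over $G$. This proves uniqueness and shows that the steps form a filtration. It is finite, since the phases of $\sigma$ are discrete and the $\Ext^*(S_i,G)$ are finite-dimensional.
\end{proof}

The same argument compares two stability conditions whose slicings have distance at most $\varepsilon$: the step at $\theta+\varepsilon$ for either one maps to the step at $\theta$ for the other.

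\begin{lem}\label{lem:levels}
{\rm i)} For adapted filtrations, $\Gamma(G,G')$ has levels $\geq0$ and $\Hom^\bullet_\kv(G,G')$ has levels $\leq2$.

{\rm ii)} A filtration of $G$ in $\kd/\kn$ is ordered if and only if its adapted lift is ordered for every $\sigma$. In this case, the cone of $\Hom^\bullet_{\kd/\kn}(G,G)\to T(G,G)$ has levels $\leq1$.
\end{lem}

\begin{proof}
Assertion i) follows from (\ref{eqn:van}) and Lemma \ref{lem:dual}, and it implies the `only if' part of ii). Given $\phi,\phi'$ and $\ell<1$, choose $\sigma$ without semistable objects of phase in $[\phi,\phi+\ell]$. By (\ref{eqn:van}), $\Gamma(G_\phi,G_{\phi'})$ has no class of level $\ell$. Dually, $\Hom_\kv^\bullet(G_{\phi'},G_\phi)$ has none of level $2-\ell$. Suppose that the adapted lift is ordered, so that $\Hom^\bullet_\kd(G,G)$ has levels in $[0,2]$. The first vanishing then excludes classes of level $\ell-1$ in $\Hom^\bullet_{\kd/\kn}(G_\phi,G_{\phi'})$. The second excludes level $2-\ell$ in the corresponding part of the cone, which by (\ref{eqn:square}) is also the cone of $\Hom^\bullet_\kd\to\Hom^\bullet_\kv$.
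\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Framed objects}\label{sec:Framed}

\subsection{} A \emph{framed object} $G$ is an object of $\kv$ together with a filtration of its image in $\kc$. Framed objects form a stable category $\kf$, with
$$\Hom^\bullet_\kf=\Hom^\bullet_\kv\times_TT^{\geq0}.$$
Here $T^{\geq0}$ is the part of $T$ that does not lower labels. The category $\kf$ is Hom-finite and idempotent complete, hence Krull--Schmidt. Its shift $[1]$ leaves the labels unchanged. We write $G\{1\}$ for $G[1]$ with all labels raised by one.

Let $\gr\,G$ be the associated graded object in $\kc$ and put
$$|G|\coloneqq\sum\nolimits_i\dim\Hom_\kc(V_i,\gr\,G).$$
We say that $G$ has \emph{rank one} if $\gr\,G$ is indecomposable. It is \emph{straight} if, in addition, its underlying object is minimal for some heart.

For $\sigma\in\Stab(\kn)$ with central charge $Z$, use the adapted filtration to define
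$$u_G(\sigma)\coloneqq\sum_\phi e^{-i\pi\phi}[G_\phi]\in K\otimes\CC\quad\text{and}\quad f_G(\sigma)\coloneqq\re Z(u_G(\sigma)).$$
Clearly $f_{G\{1\}}=f_G$. The function $f_G$ will turn out to be the normal derivative of the mass at the boundary.

\begin{lem}\label{lem:f}
{\rm i)} The adapted filtration can be refined into stable objects of $\kn$ and, for each label of $\gr\,G$, one further piece. The classes of these further pieces lie in the weight lattice, and the sum of their norms is at most $C|G|$, where $C$ depends only on $\kn$. In particular, $f_G(\sigma)\geq-C|G||Z|$.

{\rm ii)} For an exact triangle $G'\to G\to G''$ in $\kf$ one has $f_G\leq f_{G'}+f_{G''}$.
\end{lem}

\begin{proof}
i) Let $V$ be the cone of the universal morphism from $\ks({\geq}\phi)$ to $G_\phi$; the source lies in $\ks(\phi)$. The universal morphism from $V$ to $\ks({<}\phi+1)$ has its target $Y$ in $\kh\coloneqq\ks[\phi,\phi+1)$. Its fibre $E$ is minimal for $\kh$, so the number of indecomposable summands of $E$ is that of $G_\phi$ in $\kc$. As $\Hom(\kh,V)=0$, the object $Y$ embeds into the universal object of $\kh$ mapping to $E[1]$. By b), this bounds $[V]=[E]+[Y]$ as claimed.

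ii) For $\theta_0\ll0$,
$$f_G(\sigma)=\re\big(e^{-i\pi\theta_0}Z[G]\big)+\pi\int_{\theta_0}^\infty\im\big(e^{-i\pi\theta}Z[G_{>\theta}]\big)\,d\theta.$$
So it suffices to show that $[G_{>\theta}]=[G'_{>\theta}]+[G''_{>\theta}]-[Y]$ for some $Y\in\kh\coloneqq\ks(\theta,\theta+1]$.

Put $B\coloneqq G'_{\leq\theta}[1]$. The morphism $G''_{>\theta}\to B$ comes with a null-homotopy in $\kc$, so it defines a class in $H^0\Gamma(G''_{>\theta},B)$. This class is a morphism from $G''_{>\theta}$ to the universal object of $\kh$ mapping to $B$. Let $Y$ be the smallest subobject through which it factors, and let $A$ be the fibre of $G''_{>\theta}\to Y$. Then $G''\to G'[1]$ lifts to a morphism of pairs $(A\to G'')\to(G'_{>\theta}\to G')[1]$. Its fibre $A'\to G$ lifts the step of $G$ at $\theta$.

By the minimality of $Y$, the object $A$ has no morphisms to $\ks({\leq}\theta)$, and so neither has $A'$. The cone $G/A'$ is an extension of $G''_{\leq\theta}$ by the fibre of $Y\to B$, and these receive no morphisms from $\ks({>}\theta)$. Hence $A'=G_{>\theta}$.
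\end{proof}

\subsection{} By Lemma \ref{lem:dual}, the spaces $\Ext^1(\gr\,G,\gr\,G)$ and $\End(\gr\,G)$ of graded morphisms are dual to each other.

\begin{lem}\label{lem:lift}
A class in $\Ext^1(\gr\,G,\gr\,G)$ lifts to $\Ext^1_\kf(G,G)$ if and only if it annihilates the image of $\End_\kf(G)$.
\end{lem}

\begin{proof}
Write $D=\Hom_\kv^\bullet(G,G)$, $T=T(G,G)$, and $M=D\times_TT^{\geq0}$. The cone $M'$ of $M\to\gr^0T$ is the push-out of $T/D\leftarrow T\to T/T^{>0}$. Under $T^*\cong T[1]$, the duals of these two quotients are $D[1]$ and $T^{\geq0}[1]$. So $M'^*\cong M[1]$, and $H^1(\gr^0T)\to H^1(M')$ is the transpose of $H^0(M)\to H^0(\gr^0T)$.
\end{proof}

\begin{prop}\label{prop:straight}
Let $\nu$ be a real function on the framed objects whose labels lie in a fixed finite subset of $\RR/\ZZ$. Assume:

{\rm i)} $\nu$ is additive on direct sums, subadditive on exact triangles, and invariant under $\{1\}$.

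{\rm ii)} $\nu(G)\geq-C|G|$ for some constant $C$.

{\rm iii)} The values of $\nu$ on objects of rank one form a well-ordered set.

\noindent Let $\eta\geq0$. If $\nu(G)\geq-\eta|G|$ holds for all straight $G$, then it holds for all $G$.
\end{prop}

\begin{proof}
\emph{Step 1. There is a $\kappa>0$ such that any $G$ without direct summands of rank one has a self-extension $G'$ with $|G'|\leq(2-\kappa)|G|$.}

Write the semisimple quotient of $\End(\gr\,G)$ as $\bigoplus\End(W_b)$, and let $\mathfrak s$ be the image of $\End_\kf(G)$ in it. Since idempotents lift, $\mathfrak s$ contains no idempotent of rank one. Let $z$ be an element of maximal rank in the orthogonal complement $\mathfrak s^\perp$ for the trace form. Then $z'({\rm Ker}\,z)\subset{\rm Im}\,z$ for all $z'\in\mathfrak s^\perp$, as otherwise a general $z+tz'$ would have larger rank (cf.\ \cite{Fla}). Hence $x\otimes y\in\mathfrak s$ for all $x\in{\rm Ker}\,z_b$ and $y\in({\rm Im}\,z_b)^\perp$, which forces $y(x)=0$. So ${\rm Ker}\,z\subset{\rm Im}\,z$ and
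$$\rk\,z\geq\tfrac12\sum\dim W_b\geq\kappa|G|.$$
The functional $e\mapsto{\rm tr}(ze)$ on $\End(\gr\,G)$ is a class $\zeta\in\Ext^1(\gr\,G,\gr\,G)$. By Lemma \ref{lem:lift}, it comes from a self-extension $G'$. By functoriality of the duality, composition with $\zeta$ has rank $\rk\,z$ on $\bigoplus_i\Hom_\kc(V_i,\gr\,G)$. Therefore $|G'|\leq2|G|-\rk\,z$.
\smallskip

\emph{Step 2.} Let $c\geq0$ be minimal such that $\nu'(G)\coloneqq\nu(G)+c|G|$ is non-negative on objects of rank one. Then $\nu'$ again satisfies i) and ii). \emph{We claim that $\nu'\geq0$ on all objects.}

By ii), $\nu'(G)<0$ implies $|G|>0$, and the ratio $\nu'(G)/|G|$ is bounded below. Suppose it is negative for some $G$. Discarding the summands of rank one does not increase it. Step 1 then yields an object whose ratio is at least $2/(2-\kappa)$ times as negative. Iterating contradicts the lower bound.
\smallskip

\emph{Step 3. If $c>0$, then $\nu'$ vanishes on a straight object.} This gives $c\leq\eta$ and concludes the proof.

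Call $G$ extremal if $\nu'(G)=0$. By Step 2, direct summands and extensions of extremal objects are extremal. On such extensions $|\cdot|$ is additive, since $c>0$. So every self-extension class of an extremal $G$ vanishes on $\gr\,G$, and Lemma \ref{lem:lift} shows that $\End_\kf(G)\to\End(\gr\,G)$ is surjective. It follows that $G$ is a direct sum of indecomposable objects of rank one and of an object of $\kn$. Applying the surjectivity to $G_1\oplus G_2$, one also finds that two indecomposable extremal objects of rank one with $\gr\,G_1\cong\gr\,G_2$ are isomorphic.

By iii), there is an indecomposable extremal object $V$ of rank one. A class $\xi\in\Ext^k_\kv(V,V)$ with $k\geq1$ defines a morphism $V\to V\{k-1\}[1]$ in $\kf$. Its fibre $G$ is extremal and $\gr\,G\cong\gr(V\oplus V\{k-1\})$. So $G\cong V\oplus V\{k-1\}\oplus Y$ with $Y\in\kn$. Comparing $\dim\Hom_\kv(V,G)$ with the long exact sequence shows that $\xi=0$. Thus $\Ext^{>0}_\kv(V,V)=0$, and $V$ is straight by c).
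\end{proof}

\subsection{} Let $G\in\kd$ be filtered modulo $\kn$. It defines a framed object, and a vector
$$u^\perp\coloneqq\sum e^{-i\pi\phi}v(G_\phi)^\perp,$$
where $(~)^\perp$ is the projection to $K^\perp$. If $\kn=0$, the next result is Lemma \ref{lem:match} integrated against $\mu$. In general it says more, because projecting away from $K$ increases the Mukai square.

\begin{prop}\label{prop:perp}
If the filtration of $G$ in $\kd/\kn$ is ordered and $f_G\geq0$ on $\Stab(\kn)$, then
$$(u^\perp.\bar u^\perp)\leq h(G).$$
\end{prop}

\begin{proof}
Let $E$ be a framed object whose labels are congruent modulo $\ZZ$ to labels of $G$, and put $T=T(E,G)$. Consider exact triangles $T_+\to T\to T_-$ of filtered complexes, with graded pieces of finite-dimensional cohomology in each degree, such that $T_+$ has levels $\geq0$ and $T_-$ has levels $\leq1$. Let $C$ be the fibre of $\Hom^\bullet_\kv(E,G)\to T_-$. Choose lifts $E_\phi,G_{\phi'}\in\kv$ of the graded pieces and put
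$$\varepsilon_p\coloneqq\chi\Big({\rm fibre}\big(\bigoplus\Hom_\kv^\bullet(E_\phi,G_{\phi'})\to\gr^pT_-\big)\Big)-\sum\chi([E_\phi],[G_{\phi'}]),$$
both sums being over $\phi'-\phi=p$. These fibres have finite-dimensional cohomology, as $\Gamma$ is bounded below and $\Hom_\kv^\bullet$ is bounded above. Changing a lift by an object of $\kn$ changes both terms equally, so $\varepsilon_p$ does not depend on the lifts. Define
$$n_s\coloneqq h(C)+\sum e_s(p)\,\varepsilon_p.$$

Call the triangle a \emph{cut} at $s$ if $T_+$ has levels $>s$ and $T_-$ has levels $\leq s$. Any triangle can be turned into a cut: first move the generators of $T_+$ of level $\leq s$ to $T_-$, and then those of $T_-$ of level $>s$ to $T_+$. Each generator moved lowers $\sum e_s(p)\varepsilon_p$ by one and raises $h(C)$ by at most one. So $n_s$ does not increase.

All cuts give the same value of $n_s$. Indeed, let $T_+^0\subset T$ be spanned by the generators of level $>s$. For any cut there are morphisms $T_+^0\to T_+\to T_+^0$ over $T$, and their composition is an isomorphism. So $T_+\cong T_+^0\oplus J$, where $J\to T$ is zero. Then $J[1]$ is a summand of $T_-$. Thus $J$ has levels in $(s,s+1]$ and no differential, and its contributions to $n_s$ cancel. Denote the common value by $\nu_s(E)$ and put $\nu\coloneqq\int\nu_s\,d\mu$.

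We check the assumptions of Proposition \ref{prop:straight}. Additivity and invariance under $\{1\}$ are clear. For an exact triangle of framed objects, cuts for the two outer terms extend to a cut for the middle one, as there are no morphisms from levels $>s$ to levels $\leq s$. The $\varepsilon_p$ then add up and $h(C)$ is subadditive. For the cut $T_+^0$, the numbers $\varepsilon_p$ depend only on $\gr\,E$, and do so additively. Since $h(C)\in\ZZ_{\geq0}$, and $\nu_s$ is constant in $s$ on each of finitely many fixed intervals, ii) and iii) follow.

Now let $E$ be straight, with label $\psi$ and minimal for $\kh$. Then $w\coloneqq-\chi([E],-)$ is non-negative on $\kh$. Take the filtrations adapted to the slicing with $\ks(\psi)=\kh$; that of $E$ is trivial. For any cut, the triangles $\Gamma\to C\to T_+$ and $T_-[-1]\to C\to\Hom^\bullet_\kv$ and Lemma \ref{lem:levels}, i) show that $C$ has levels in $[0,2]$. By Lemma \ref{lem:match} and (\ref{eqn:cos}),
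$$\nu(E)\geq-\sum_\phi\cos(\pi(\phi-\psi))\,\chi([E],[G_\phi])=\re\big(e^{i\pi\psi}w(u_G)\big).$$
The right hand side is a limit of values of $f_G$, for $e^{i\pi\psi}w$ is a limit of central charges compatible with this slicing. So $\nu(E)\geq0$.

Proposition \ref{prop:straight} now gives $\nu(G)\geq0$. For $E=G$, Lemma \ref{lem:levels}, ii) allows us to take $T_+=\Hom^\bullet_{\kd/\kn}(G,G)$. Then $C\cong\Hom^\bullet_\kd(G,G)$ by (\ref{eqn:square}), and $\varepsilon_p=-\sum(v(G_\phi)^\perp.v(G_{\phi'})^\perp)$. Therefore
$$0\leq\nu(G)\leq\int n_s\,d\mu=h(G)-(u^\perp.\bar u^\perp),$$
as claimed.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{The mass near the boundary}\label{sec:Boundary}

\subsection{} We treat two situations at once.
\smallskip

(I) $\km=\kd=\ka_X$ and $\Sigma=\Stab^\dagger(\ka_X)$. The object $G$ is arbitrary, it carries its Harder--Narasimhan filtrations, and $f=m_G$.

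(II) $\km\subset\kd$ is an ADE subcategory and $\Sigma=\Stab(\km)$. The object $G$ has an ordered filtration modulo $\km$, it carries the adapted lifts, and $f=f_G$. Central charges are extended by zero on $K(\km)^\perp$.
\smallskip

In both cases the filtration at $\sigma\in\Sigma$ is ordered, and $f(\sigma)=\re Z_\sigma(u(\sigma))$ with $u(\sigma)=\sum e^{-i\pi\phi}v(G_\phi)$. The filtration refines into \emph{factors}. These are stable objects of $\km$ and, in case (II), the further pieces of Lemma \ref{lem:f}, which have fixed labels and classes in a fixed finite set.

For $\sigma'$ close to $\sigma$, the filtration at $\sigma'$ refines the one at $\sigma$, and the labels move by $O(|Z_{\sigma'}-Z_\sigma|)$. Hence
$$0\leq f(\sigma')-\re Z_{\sigma'}(u(\sigma))=O(|Z_{\sigma'}-Z_\sigma|^2).$$
So $df=\re dZ(u)$, and $f$ is convex along line segments of central charges.

Let $Z_0$ be a point of $\kp^+$ in case (I), and any central charge in case (II). The roots in its kernel form a finite root system $R$. Choose a Euclidean norm with $R\perp R^\perp$, a small ball $U$ around $Z_0$, and a connected component $\widetilde U$ of its preimage in $\Sigma$. For $\sigma\in\widetilde U$ write $Z_\sigma=Z_0+\xi$, and let $\sigma_t$, $0<t\leq1$, be the lift of $Z_0+t\xi$ with $\sigma_1=\sigma$.

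\begin{lem}\label{lem:boundary}
{\rm i)} The objects of $\km$ whose stable factors have classes in $R$ form an ADE subcategory $\kn$ with root system $R$, independent of $\sigma\in\widetilde U$. The map $\sigma\mapsto(\xi|_{R^\perp},\sigma|_\kn)$ identifies $\widetilde U$ with a ball around the vertex of the cone $\Hom(R^\perp,\CC)\times\Stab(\kn)$.

{\rm ii)} There is an ordered filtration of $G$ modulo $\kn$ with the following property. For $\sigma\in\widetilde U$ and small $t$, the filtration at $\sigma_t$ refines its lift adapted to $\sigma|_\kn$, and the labels differ by $O(t)$. Let $u^\perp$ and $f^\kn_G$ be the associated vector and function, and put
$$f_0\coloneqq\re Z_0(u^\perp),\qquad D(\sigma)\coloneqq\re\xi(u^\perp)+f_G^\kn(\sigma|_\kn).$$
Then $f(\sigma_t)=f_0+tD(\sigma)+o(t)$ and $f(\sigma)\geq f_0+D(\sigma)\geq f_0-O(|\xi|)$.

{\rm iii)} As $\widetilde U$ varies, $f_0$ stays in a closed discrete subset of $\RR$. Moreover, $f_0+C\leq e^{C|\xi|}(f(\sigma)+C)$ for a constant $C$ independent of $\widetilde U$.
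\end{lem}

\begin{proof}
i) Classes of stable objects satisfy $(v)^2\geq-2$. On those outside $R$, one has $|Z(v)|\geq B|v|$ for all $Z\in U$ and some $B>0$, cf.\ \cite[Lem.\ 8.1]{BrK3}. Call a stable object \emph{light} if its class is in $R$. For $U$ small, light objects have less than half the mass of any other stable object.

Let $\kn$ be the triangulated subcategory generated by the light objects. If two stability conditions are close, a light object for one has only light factors for the other. So $\kn$ is independent of $\sigma$. For the same reason, the light objects and their phases are constant along $\sigma_t$. By the triangle inequality for the mass \cite[Prop.\ 3.3]{Ike}, the mass of $Y\in\kn$ tends to zero with $t$. Hence $Y$ and its direct summands have only light factors for small $t$, and then for all $t$.

Thus $\sigma$ restricts to $\kn$, and its heart there has finite length. The simple objects are light, hence spherical. Their classes lie in an open half-space and have pairwise non-negative products, so they form an ADE configuration. Every root is the class of a semistable object, see \cite[Thm.\ 29.2]{BLM} resp.\ \cite[Sec.\ 4]{BDL}, so the root system of $\kn$ is all of $R$. The map in i) is a morphism of connected coverings of $U\setminus\bigcup\delta^\perp$. Its target is simply connected by b), so it is an isomorphism.

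ii) and iii) Along $\sigma_t$ the phases of all stable objects move with uniformly bounded speed, so the labels of $G$ stay bounded. The light factors contribute positively to the derivative $\re\xi(u(\sigma_t))$ of $f(\sigma_t)$. The others contribute at least $-C|\xi|(f(\sigma_t)+C)$, for $C$ large. Integration gives
$$f(\sigma_t)+C\leq e^{C|\xi|}(f(\sigma)+C).$$
So the factors that are not light are bounded in number and have their classes in a finite set. Their labels are therefore within $O(t)$ of a finite set $\Theta$. The labels of the light factors lie in a fixed discrete set. Hence, for $\theta$ outside a discrete set, $G_{>\theta}$ is independent of small $t$.

The resulting \emph{limit filtration} is ordered and adapted to $\sigma|_\kn$, since the required vanishings hold at $\sigma_t$ for small $t$. The estimates are uniform when $\sigma$ moves along a compact path in $\widetilde U$. For $\theta\notin\Theta$ and small $t$, only light factors cross $\theta$ along such a path. So the limit filtration modulo $\kn$ is independent of $\sigma$. It is ordered by i) and Lemma \ref{lem:levels}, ii).

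It follows that $u(\sigma_t)$ tends to $u^\perp+u_G(\sigma|_\kn)$, which gives the expansion of $f(\sigma_t)$. The lower bounds follow from convexity and Lemma \ref{lem:f}, i). Finally, $f_0$ is a sum of numbers $|Z_0(v)|$ with $(v)^2\geq-2$ and, in case (II), of a number from a finite set. Such sums form a closed discrete set.
\end{proof}

\begin{cor}\label{cor:perp}
Let $G\in\kd$ have an ordered filtration modulo an ADE subcategory $\km$, with associated vector $u^\perp$. Let $c\geq0$ be minimal with $f_G(\sigma)\geq-c|Z_\sigma|$ on $\Stab(\km)$. Then
$$(u^\perp.\bar u^\perp)\leq h(G)+c^2.$$
\end{cor}

\begin{proof}
By Proposition \ref{prop:perp} we may assume $c>0$. Take a sequence with $|Z|=1$ along which $f_G$ tends to $-c$ and $Z$ tends to some $Z_0$. By Lemma \ref{lem:boundary}, iii), there is a component $\widetilde U$ with $f_0=-c$. On it, $D(\sigma)+c\re\langle\xi,Z_0\rangle\geq0$. Varying the two factors in Lemma \ref{lem:boundary}, i) separately, we find that $f_G^\kn\geq0$, and that the vector attached to the filtration modulo $\kn$ is $u^\perp+u'$, with $u'\in K(\km)\otimes\CC$ of norm $c$. Now apply Proposition \ref{prop:perp} to $\kn$.
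\end{proof}

\subsection{} Let $\km$ be an ADE subcategory, $K=K(\km)\otimes\RR$, and let $d$ be the path metric on $\Stab(\km)$ induced by the flat metric of $\Hom(K,\CC)$. A point $x$ of the completion is given by a central charge $Z_0$ and a component $\widetilde U$ as above; it is the common limit of the paths $\sigma_t$ in $\widetilde U$. By Lemma \ref{lem:boundary}, ii), the lower semi-continuous extension of $f$ takes the value $f_0$ at $x$.

We shall use Ekeland's principle \cite{Eke}. Let $g\geq0$ be a lower semi-continuous function on a complete metric space, $y$ a point, and $\varepsilon>0$. Then there is a point $x$ with $g(x)+\varepsilon d(x,y)\leq g(y)$ and $g(x')\geq g(x)-\varepsilon d(x,x')$ for all $x'$.

\begin{lem}\label{lem:distance}
For a straight object $L$ there is a point $x_L$ in the completion of $\Stab(\km)$ such that, for all $\sigma$,
$$d(\sigma,x_L)^2\leq|Z_\sigma|^2+2f_L(\sigma)+|[L]|^2.$$
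\end{lem}

\begin{proof}
By b) we may assume $L=V_i$, with label $\psi$. Put $w\coloneqq-\chi([L],-)$ and denote the right hand side by $g(\sigma)^2$. As $f_L(\sigma)\geq\re(e^{-i\pi\psi}Z_\sigma[L])$, we have $g(\sigma)^2\geq|Z_\sigma-e^{i\pi\psi}w|^2$. Take $g\geq0$ and extend it to the completion.

Attach $n$ new vertices to the vertex $i$ of the Dynkin diagram. Let $\kd\supset\km$ be the 2-Calabi--Yau category generated by spherical objects with this graph, and let $G$ be the sum of the $n$ new ones, with label $\psi$. Its framed object is $L^{\oplus n}$. Since $\Gamma(G,G)$ lives in degrees $\geq2$, the filtration is ordered modulo $\km$. So we are in situation (II), with $f=nf_L$.

Let $x$ be a point of the completion, with subcategory $\kn$. Write $nu'$ for the component in $K\otimes\CC$ of the vector $u^\perp$ at $x$, and $nc$ for the constant of Corollary \ref{cor:perp} for $f^\kn_G$. Here $u'$ and $c$ do not depend on $n$. The projection of $v(G)$ to $K^\perp$ has square $n^2|w|^2-2n$, and $h(G)=2n$. So the corollary, applied to $\kn$, gives $n^2(|w|^2-|u'|^2-c^2)\leq4n$. Letting $n\to\infty$, we obtain $|u'|^2+c^2\geq|w|^2$. By Lemma \ref{lem:boundary}, the steepest rate of descent of $g^2/2$ along the paths $\sigma_t$ issuing from $x$ is
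$$\big(|Z_0|^2+2\re Z_0(u')+|u'|^2+c^2\big)^{1/2}\geq g(x).$$
So $g$ has rate of descent at least one wherever $g>0$. By Ekeland's principle, for any $\sigma$ and $\varepsilon<1$ there is a zero $x$ of $g$ with $\varepsilon d(\sigma,x)\leq g(\sigma)$.

It remains to see that $g$ has only one zero. At a zero, $Z_0=e^{i\pi\psi}w$ and $f_L=-|w|^2$. Choose $\sigma\in\widetilde U$ with $e^{-i\pi\psi}Z_\sigma$ real. Then $\kh\coloneqq\ks(\psi)$ is a heart on which $w\geq0$, and $\kn$ is generated by its simple objects with $w=0$. The adapted filtration builds $L$ from shifts of objects $Y_k\in\kh$ and one object $E$ that is minimal for $\kh$. By b), $E$ is the image of $L$ under a product of twists, so $|[E]|=|w|$. Now
$$-|w|^2=w[E]+\sum w[Y_k]$$
forces $[E]=[L]$ and $Y_k\in\kn$. Then $E$ is completely orthogonal to $\kn$, so it splits off and $L\cong E$. Thus $L$ is minimal for $\kh$, and $\kn$ is the orthogonal of $L$ in $\km$.

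A second zero therefore has the same subcategory $\kn$. Near it, choose $\sigma'$ with $Z_{\sigma'}=Z_\sigma$ and $\sigma'|_\kn=\sigma|_\kn$, and let $\kh'$ be its heart. As $L$ is minimal for both hearts, the $\kh$-cohomology objects of any $Y\in\kh'$ in non-zero degrees lie in $\kh\cap\kn=\kh'\cap\kn$. An extreme one would give a negative extension between objects of $\kh'$. So $\kh'=\kh$ and $\sigma'=\sigma$.
\end{proof}

\begin{prop}\label{prop:twopoint}
There is a constant $C$ such that, for every framed object $G$ and all $\sigma_\pm\in\Stab(\km)$ with central charges $Z_\pm$,
$$f_G(\sigma_+)+f_G(\sigma_-)\geq-C|G|\big(2|Z_+|^2+2|Z_-|^2-d(\sigma_+,\sigma_-)^2\big)^{1/2}.$$
\end{prop}

\begin{proof}
Denote the left hand side by $\nu(G)$. By Lemma \ref{lem:f}, it satisfies the assumptions of Proposition \ref{prop:straight} for any finite set of labels modulo $\ZZ$. So it suffices to consider a straight object $L$. Rescaling Lemma \ref{lem:distance} by $a>0$ gives $d(\sigma_\pm,ax_L)^2\leq|Z_\pm|^2+2af_L(\sigma_\pm)+a^2|[L]|^2$. Hence
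$$d(\sigma_+,\sigma_-)^2\leq2|Z_+|^2+2|Z_-|^2+4a\nu(L)+4a^2|[L]|^2.$$
If $\nu(L)<0$, take $a=-\nu(L)/(2|[L]|^2)$. The claim follows, as $|[L]|$ takes only finitely many values.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Lines and cubic surfaces}\label{sec:Lines}

\subsection{}\label{sec:objects} Let $i^*\colon\Db(X)\to\ka_X$ be the left adjoint of the inclusion, so that $\lambda_j=v(i^*\ko_\ell(j))$ for a line $\ell\subset X$. The normal bundle of $\ell$ has degree one. So for $E\in\ka_X$,
\begin{equation}\label{eqn:restrict}
\Ext^k(i^*\ko_\ell(j),E)\cong H^{k-3}(\ell,E|_\ell(1-j)).
\end{equation}

Let $G_\ell$ be the kernel of the evaluation map $\ko_X^{\oplus4}\to I_\ell(1)$. By \cite[Sec.\ 5]{KM} it is a simple sheaf in $\ka_X$. One has $G_\ell[2]\cong i^*\ko_\ell(1)$ and $v(G_\ell)=\lambda_1$. On a line disjoint from $\ell$ it restricts to $\ko^{\oplus2}\oplus\ko(-1)$.

Next, let $S\subset X$ be a smooth cubic surface cut out by a $\PP^3$, and let $M$ be the pull-back of $\ko(1)$ under a blow-down $S\to\PP^2$. Then $M(-1)$ and $M(-2)$ have no cohomology, so the kernel $M_S$ of $\ko_X^{\oplus3}\to M$ lies in $\ka_X$, cf.\ \cite{LLMS}. A morphism $M_S\to M_{S'}$ extends to the reflexive hulls $\ko_X^{\oplus3}$ and is determined by the induced morphism $M\to M'$. So $M_S$ is simple, and $\Hom(M_S,M_{S'})=0$ for $S\ne S'$.

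By Serre duality, the twisted derived dual $F_S\coloneqq M_S^\vee(-1)$ lies in $\ka_X$ as well. On a line disjoint from $S$ it restricts to $\ko(-1)^{\oplus3}$. Its Chern character is a polynomial in the hyperplane class, so $v(F_S)\in A_2$, and (\ref{eqn:restrict}) gives $v(F_S)=-\lambda_1-2\lambda_2$. This class has square $6$ and is orthogonal to $\lambda_1$.

Suppose that $\ell$, $\ell'$, and $S$ are pairwise disjoint and that $S'\ne S$. Then (\ref{eqn:restrict}) and Serre duality yield $h(G_\ell)=6$, $h(F_S)=10$, and
\begin{equation}\label{eqn:dims}
\dim\Ext^*(G_\ell,G_{\ell'})=2,\quad\dim\Ext^*(F_S,F_{S'})=6,\quad\Ext^*(G_\ell,F_S)=0.
\end{equation}

\subsection{} Let $Z_*\in\kp_0^+$ be a normalized central charge whose real and imaginary parts span $A_2\otimes\RR$; the central charge of \cite{BLMS} spans this plane. Note that $Z_*(N)\subset\CC$ is a lattice. For $a\in A_2$ and $v\in N$, one has $(a.v)=\re\big(Z_*(a)\overline{Z_*(v)}\big)$.

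\begin{lem}\label{lem:unique}
Assume $\ell\cap S=\emptyset$. Up to even shifts, there is at most one stability condition on $\ka_X$ with central charge $Z_*$ for which $G\coloneqq G_\ell$ and $F\coloneqq F_S$ are semistable.
\end{lem}

\begin{proof}
We first show that the phases satisfy $|\phi_G-\phi_F|<1$. Let $E=i^*\ko_{\ell'}(2)$ for a general line $\ell'$. By (\ref{eqn:restrict}), $\Ext^*(E,G)$ and $\Ext^*(E,F)$ are concentrated in degree four. Let $H^k$ be the cohomology objects of $E$ for the heart $\ks(\phi_G-\frac12,\phi_G+\frac12]$. Only $\Ext^0,\Ext^1,\Ext^2$ occur between objects of a heart, so $\Ext^1(H^k,G)$ is a subquotient of $\Ext^{1-k}(E,G)$. Its dimension is at least $(v(H^k).v(G))$. Hence every Harder--Narasimhan factor of $E$ that is not orthogonal to $v(G)$ has phase at distance $<\frac12$ from $\phi_G+3$. The same holds for $F$.

So it is enough to find a factor that is orthogonal to neither class. If there were none, the sum $a$ of the classes of the factors orthogonal to $v(F)$ would satisfy $(a.\lambda_1)=(\lambda_2.\lambda_1)=-1$ and $(a.\lambda_1+2\lambda_2)=0$. This is impossible by parity.

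Now let $\ks,\ks'$ be the slicings of two such stability conditions. By the above, after an even shift they assign the same phases to $G$ and to $F$. Let $E\in\ks'(\phi)$, and let $A$ be its first Harder--Narasimhan factor for $\ks$, of phase $\phi^+$. Some shift $W$ of $G$ or $F$ has phase $\psi\in[\phi^+,\phi^++\frac12)$. Then $(v(W).v(A))>0$, so $\Ext^1(W,A)\ne0$. This space injects into $\Ext^1(W,E)$, whence $\phi^+\leq\psi\leq\phi+1$. Thus $\ks'({\leq}\phi)\subset\ks({\leq}\phi+1)$ for all $\phi$, and likewise with $\ks$ and $\ks'$ exchanged.

The rest follows \cite[Lem.\ 6.4]{BrStab}. The $\ks$-truncation $E_{>\phi}$ lies in $\ks(\phi,\phi+1]\subset\ks'({>}\phi-1)$. Being an extension of $E$ by $E_{\leq\phi}[-1]$, it also lies in $\ks'({\leq}\phi)$. If it were non-zero, its central charge would lie in two disjoint half-planes. So $\ks'({\leq}\phi)\subset\ks({\leq}\phi)$ and, by symmetry, $\ks=\ks'$.
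\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Proofs}\label{sec:Proofs}

\subsection{Proof of Theorem \ref{thm:mass}}
We use the following facts from \cite[Sec.\ 2 and Prop.\ 3.7]{FLL}, based on \cite{All}. The space $P^+$ is a Hadamard manifold and the $\delta^\perp$ are totally geodesic. The function $m\coloneqq m_G$ is convex along geodesics contained in $\ky$. The space $\overline\ky$ is geodesic. Its points $b$ over $p\in P^+$ correspond to the components $V\subset\ky$ of the preimage of a small ball around $p$, and these are simply connected. Geodesics issuing from $b$ are radial near $b$.

The radial contraction $y\mapsto y_t$ of $V$ towards $b$ multiplies lengths by at most $t$, and so it extends to the closure $\overline V$. Let $Z_0$ be a normalized central charge for $p$. The tangent space at $p$ is $\Hom(p^\perp,\CC)$, and $\exp_p(t\xi)$ has normalized central charge $Z_0+t\xi+O(t^2)$. By Lemma \ref{lem:boundary}, i), the exponential map identifies $V$ with a ball in the flat cone
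$$\Hom(p^\perp\cap R^\perp,\CC)\times\Stab(\kn),$$
whose metric we denote by $d_0$.

On a ball of radius proportional to $t$ around $Z_0+t\xi$, the mass is convex and equal to $f_0+O(t)$. So it is Lipschitz on the ball of half that radius, uniformly in $t$, and the error $O(t^2)$ does not affect the expansion in Lemma \ref{lem:boundary}, ii). Thus $m(y_t)=f_0+tD(y)+o(t)$ for $y\in V$. Convexity in $t$ gives
\begin{equation}\label{eqn:radial}
m(y)\geq f_0+D(y)\quad\text{and}\quad m(y_t)\leq(1-t)f_0+t\,m(y).
\end{equation}
In particular $m(b)=f_0$, and the second inequality extends to $\overline V$.
\medskip

i) For $\varepsilon>0$, Ekeland's principle provides a point $b\in\overline\ky$ with $D(y)\geq-\varepsilon|y|$ on $V$. Write $u^\perp=u_++u_-$, with $u_+\in p\otimes\CC$ and $u_-\in p^\perp\otimes\CC$, and let $c$ be the constant of Corollary \ref{cor:perp} for $f_G^\kn$. The bound on $D$ says that $|u_-|^2+c^2\leq\varepsilon^2$. As $|Z_0|^2=2$, the corollary gives
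$$\tfrac12m(b)^2\leq|u_+|^2=(u^\perp.\bar u^\perp)+|u_-|^2\leq h(G)+\varepsilon^2.$$

ii) Let $\gamma$ be a unit speed geodesic with $\gamma(0)=b$. By lower semi-continuity and (\ref{eqn:radial}), $m\circ\gamma$ is continuous. So it suffices to show that $m(x_+)+m(x_-)\geq2m(b)$ for $x_\pm=\gamma(\pm s)$ and small $s$.

Choose $y_\pm\in V$ at distance less than $\varepsilon$ from $x_\pm$, with $m(y_\pm)\leq m(x_\pm)+\varepsilon$. Then $|y_\pm|\leq s+\varepsilon$ and $d(y_{+,t},y_{-,t})\geq2t(s-\varepsilon)$. Dividing by $t$ and letting $t\to0$ gives $d_0(y_+,y_-)\geq2(s-\varepsilon)$. Hence
$$2|y_+|^2+2|y_-|^2-d_0(y_+,y_-)^2\leq16s\varepsilon.$$
The left hand side is the sum of the corresponding non-negative expressions for the two factors of the cone. For the linear factor, that expression is the squared norm of the sum of the two vectors. For $\Stab(\kn)$ it is the one in Proposition \ref{prop:twopoint}. Therefore $D(y_+)+D(y_-)\geq-O(\sqrt\varepsilon)$. Now use (\ref{eqn:radial}) and let $\varepsilon\to0$.\qed

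\subsection{Proof of Theorem \ref{thm:Stab}}\label{sec:proofStab}
We first note that ${\rm Im}(\rho)=\Aut^+$. One inclusion is the main result of \cite{GZ}. If it were strict, the image would contain the reflection in $\lambda_1$, which reverses the orientation \cite[Lem.\ 2.3]{Huy}. This reflection remains a Hodge isometry on all deformations of $X$. By \cite[Thm.\ 5.1]{Huy}, an autoequivalence inducing it would deform over a Zariski open set of cubics, contradicting \cite[Thm.\ 1.2, ii)]{Huy}.

So for $\Phi\in\Aut(\ka_X)$, the component $\Sigma\coloneqq\Phi(\Stab^\dagger(\ka_X))$ again covers $\kp_0^+$, and Theorem \ref{thm:mass}, i) holds for it. For a large integer $n$, choose $a=\lceil\sqrt3n\rceil$ pairwise disjoint lines $\ell_j$ and $n$ general cubic surfaces $S_k$, and put
$$H\coloneqq\bigoplus G_{\ell_j}\oplus\bigoplus F_{S_k}.$$
By (\ref{eqn:dims}), $h(H)=2a^2+6n^2+O(n)=12n^2+O(n)$. So there is a normalized $\sigma_n\in\Sigma$ with
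$$m_H(\sigma_n)\leq2\sqrt6\,n+O(1)=\sqrt2\,a+\sqrt6\,n+O(1).$$
On the other hand, each summand $E$ has mass at least $|Z(E)|\geq\sqrt{(v(E))^2}$, which is $\sqrt2$ resp.\ $\sqrt6$. So all but $O(\sqrt n)$ summands have mass within $n^{-1/2}$ of this bound.

The difference $|Z(v)|^2-(v)^2$ is the squared norm of the component of $v$ orthogonal to the plane of $Z$. It follows that the plane of $\sigma_n$ tends to $A_2\otimes\RR$. After a rotation, we can thus deform $\sigma_n$ to some $\sigma\in\Sigma$ with central charge $Z_*$, changing all masses by a factor $1+o(1)$. The possible masses at $Z_*$ form a discrete set. So for large $n$, all but $O(\sqrt n)$ summands satisfy $m_E(\sigma)=|Z_*(E)|$. The phases of the factors of such an $E$ are congruent modulo $2$. By Serre duality its filtration splits, and since $E$ is simple, it is semistable.

Apply this to $\Sigma$ and to $\Stab^\dagger(\ka_X)$ with the same $H$. We find one pair $(G_\ell,F_S)$ that is semistable for a point over $Z_*$ in each of the two components. Both components are stable under $[2]$, so they coincide by Lemma \ref{lem:unique}.
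\medskip

Let $\sigma\in\Stab^\dagger(\ka_X)$ be the point just found. On $\overline\ky$ the mass of $G_\ell\oplus F_S$ is at least $\sqrt2+\sqrt6$, and equality can hold only over the plane $A_2\otimes\RR$. Equality does hold at every lift of $\sigma$ to $\ky$. By Theorem \ref{thm:mass}, ii), it holds along a geodesic joining two such lifts. This geodesic lies in a fibre of $\ky\to P_0^+$ and is therefore constant. Hence
\begin{equation}\label{eqn:Y}
\ky\cong\Stab^\dagger(\ka_X)/\widetilde{\rm GL}{}_2^+(\RR),
\end{equation}
and $\Stab^\dagger(\ka_X)$ is simply connected.

By \cite[Thm.\ 1.3]{FLL}, the convexity of $m_G$ on $\overline\ky$ for all spherical $G$ implies that $\Stab^\dagger(\ka_X)$ is even contractible. This last step is not needed for Theorem \ref{thm:Aut}.\qed

\subsection{Proof of Theorem \ref{thm:Aut}}
By Theorem \ref{thm:Stab}, ${\rm Ker}(\rho)$ acts by deck transformations on the universal cover $\Stab^\dagger(\ka_X)$ of $\kp_0^+$. The action is faithful by \cite[Thm.\ 6.1]{Ou1}. As in \cite[Sec.\ 13]{BrK3}, the group $\pi_1(\kp_0^+)$ is generated by the rotation loop, which lifts to $[2]$, and by loops around general points $Z_0$ of the hyperplanes $\delta^\perp$. We show that the latter lift to squares of spherical twists.

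Let $\widetilde U$ be a component near $Z_0$ as in Lemma \ref{lem:boundary}. Then $\kn$ is generated by one spherical object $A$, and $T_A(A)\cong A[-1]$. For $\sigma\in\widetilde U$, let $\sigma'\in\widetilde U$ be obtained by a half turn around $\delta^\perp$, so that $\sigma'|_\kn=T_A(\sigma|_\kn)$. It suffices to prove that $T_A\sigma_t=\sigma'_t$ for small $t$.

Suppose that the limit filtration of $E$ along $\sigma_t$ has the single label $\phi$. The objects $E$ and $T_AE$ are isomorphic modulo $\kn$, and the filtration of $E\oplus T_AE$ modulo $\kn$ is ordered. So the filtration of $T_AE$ modulo $\kn$ has no label other than $\phi$. Moreover, $T_AE$ with the single label $\phi$ is adapted to $\sigma'|_\kn$. By Lemma \ref{lem:adapted}, this is its limit filtration along $\sigma'_t$.

Since phases move with uniformly bounded speed along both paths, the slicings of $T_A\sigma_t$ and $\sigma'_t$ have distance $O(t)$. Their central charges agree, so they are equal for small $t$ by \cite[Lem.\ 6.4]{BrStab}.
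\medskip

Thus ${\rm Ker}(\rho)\cong\pi_1(\kp_0^+)$, with the stated generators. The group $\pi_1^{\rm st}[\kp_0^+/\Aut^+]$ consists of the pairs formed by an element of $\Aut^+$ and a lift of its action to the universal cover. Since ${\rm Im}(\rho)=\Aut^+$, the natural map from $\Aut(\ka_X)$ to this group is bijective. This proves i).

For ii), extension by the identity on the transcendental lattice identifies $\OO$ with the group of symplectic Hodge isometries. So $\rho(\Aut_s(\ka_X))=\OO^+\coloneqq\OO\cap\Aut^+$. The reflection in $\lambda_1$ lies in $\OO$ and exchanges the components of $P_0$, so $[P_0/\OO]\cong[P_0^+/\OO^+]$. By (\ref{eqn:Y}), the deck group of $\ky\to P_0^+$ is ${\rm Ker}(\rho)/\ZZ\cdot[2]$. Now argue as for i).\qed

\subsection{Proof of Corollary \ref{cor:intro}}
i) By Baily--Borel, $[P_0/\OO]$ has a finite \'etale cover by a quasi-projective variety, so its fundamental group is finitely presented. Hence so is $\Aut_s(\ka_X)$. This subgroup has finite index in $\Aut(\ka_X)$, as the transcendental lattice has only finitely many Hodge isometries.

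ii) Without roots, $\pi_1(\kp_0^+)=\pi_1(\kp^+)$ is generated by the rotation loop. For non-special $X$ one has $N=A_2$ and $\OO^+\cong\ZZ/3\ZZ$. So $\Aut_s(\ka_X)$ coincides with the infinite cyclic subgroup of \cite[Cor.\ 3.13]{Huy}.

iii) By \cite[Thm.\ 1.3]{Ou2}, $\Aut(\Db(S,\alpha))$ acts transitively on the set of connected components of the space of stability conditions. Conclude by Theorem \ref{thm:Stab}.\qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\begin{thebibliography}{99}

\bibitem{AMY} T.\ Adachi, Y.\ Mizuno, D.\ Yang, \emph{Discreteness of silting objects and t-structures in triangulated categories}, Proc.\ LMS 118 (2019).

\bibitem{AT} N.\ Addington, R.\ Thomas, \emph{Hodge theory and derived categories of cubic fourfolds}, Duke Math.\ J.\ 163 (2014).

\bibitem{AM} T.\ Aihara, Y.\ Mizuno, \emph{Classifying tilting complexes over preprojective algebras of Dynkin type}, Algebra Number Theory 11 (2017).

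\bibitem{All} D.\ Allcock, \emph{Completions, branched covers, Artin groups, and singularity theory}, Duke Math.\ J.\ 162 (2013).

\bibitem{Ami} C.\ Amiot, \emph{Cluster categories for algebras of global dimension 2 and quivers with potential}, Ann.\ Inst.\ Fourier 59 (2009).

\bibitem{BDL} A.\ Bapat, A.\ Deopurkar, A.\ Licata, \emph{Spherical objects and stability conditions on 2-CY quiver categories}, Math.\ Z.\ 303 (2023).

\bibitem{BB} A.\ Bayer, T.\ Bridgeland, \emph{Derived automorphism groups of K3 surfaces of Picard rank 1}, Duke Math.\ J.\ 166 (2017).

\bibitem{BLM} A.\ Bayer, M.\ Lahoz, E.\ Macr\`i, H.\ Nuer, A.\ Perry, P.\ Stellari, \emph{Stability conditions in families}, Publ.\ Math.\ IH\'ES 133 (2021).

\bibitem{BLMS} A.\ Bayer, M.\ Lahoz, E.\ Macr\`i, P.\ Stellari, \emph{Stability conditions on Kuznetsov components}, Ann.\ Sci.\ ENS 56 (2023).

\bibitem{BrStab} T.\ Bridgeland, \emph{Stability conditions on triangulated categories}, Ann.\ Math.\ 166 (2007).

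\bibitem{BrK3} T.\ Bridgeland, \emph{Stability conditions on K3 surfaces}, Duke Math.\ J.\ 141 (2008).

\bibitem{BrKl} T.\ Bridgeland, \emph{Stability conditions and Kleinian singularities}, IMRN (2009).

\bibitem{BPPW} N.\ Broomhead, D.\ Pauksztello, D.\ Ploog, J.\ Woolf, \emph{Partial compactification of stability manifolds via massless semistable objects}, arXiv:2208.03173.

\bibitem{Eke} I.\ Ekeland, \emph{On the variational principle}, J.\ Math.\ Anal.\ Appl.\ 47 (1974).

\bibitem{FLL} Y.-W.\ Fan, T.-J.\ Lee, C.\ Li, \emph{Contractibility of stability spaces of K3 categories I: A convexity criterion}, arXiv:2612.42107.

\bibitem{Fla} H.\ Flanders, \emph{On spaces of linear transformations with bounded rank}, J.\ LMS 37 (1962).

\bibitem{GZ} H.\ Guo, R.\ Zhang, \emph{Derived Torelli for Kuznetsov components of cubic fourfolds}, arXiv:2611.01716.

\bibitem{Huy} D.\ Huybrechts, \emph{The K3 category of a cubic fourfold}, Compos.\ Math.\ 153 (2017), arXiv:1505.01775.

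\bibitem{HMS} D.\ Huybrechts, E.\ Macr\`i, P.\ Stellari, \emph{Stability conditions for generic K3 categories}, Compos.\ Math.\ 144 (2008).

\bibitem{Ike} A.\ Ikeda, \emph{Mass growth of objects and categorical entropy}, Nagoya Math.\ J.\ 244 (2021).

\bibitem{IY} O.\ Iyama, D.\ Yang, \emph{Silting reduction and Calabi--Yau reduction of triangulated categories}, Trans.\ AMS 370 (2018).

\bibitem{Kel} B.\ Keller, \emph{Deformed Calabi--Yau completions}, J.\ Reine Angew.\ Math.\ 654 (2011).

\bibitem{KM} A.\ Kuznetsov, D.\ Markushevich, \emph{Symplectic structures on moduli spaces of sheaves via the Atiyah class}, J.\ Geom.\ Phys.\ 59 (2009).

\bibitem{LLMS} M.\ Lahoz, M.\ Lehn, E.\ Macr\`i, P.\ Stellari, \emph{Generalized twisted cubics on a cubic fourfold as a moduli space of stable objects}, J.\ Math.\ Pures Appl.\ 114 (2018).

\bibitem{LPZ} C.\ Li, L.\ Pertusi, X.\ Zhao, \emph{Derived categories of hearts on Kuznetsov components}, J.\ LMS 108 (2023).

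\bibitem{LW} J.\ Liu, Z.\ Wang, \emph{$A_\infty$-deformations of zigzag algebras via Ginzburg dg algebras}, J.\ Algebra (2023).

\bibitem{OAI} OpenAI, \emph{Harmonic heights and the Artin $K(\pi,1)$ conjecture}, preprint (2026), github.com/openai/math.

\bibitem{Ou1} G.\ Ouchi, \emph{Automorphism groups of cubic fourfolds and K3 categories}, Algebr.\ Geom.\ 8 (2021), arXiv:1909.11033.

\bibitem{Ou2} G.\ Ouchi, \emph{Connected components of spaces of stability conditions on twisted K3 surfaces}, arXiv:2612.44494.

\end{thebibliography}

\end{document}
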